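# Brownian coagulation with chipping: Smoluchowski's critical density is exact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Brownian particles on a circle which coagulate at a constant rate in their intersection local time and emit monomers at a constant rate. Neither rate is scaled. We prove that, as the circle grows, the system has a phase transition at exactly the density predicted by Smoluchowski's equation. Below this density all the mass lies in microscopic clusters. Above it the whole excess forms one macroscopic cluster, which is assembled on the diffusive scale by the Arratia flow. We also prove the predicted phase diagram of the lattice chipping model in every dimension, with critical density $\sqrt{1+w}-1$, and we classify its translation invariant stationary laws of finite density.

## 1. Introduction

Clusters that diffuse and stick together grow without bound unless something breaks them up. The simplest such mechanism is *chipping*, in which each cluster loses single units of mass at a constant rate. Chipping can keep the clusters microscopic when mass is scarce. The question is how much mass it can hold.

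Smoluchowski's theory [17] proposes an answer. With a constant coagulation kernel $\kappa$ and chipping rate $w$, the concentration $c_m$ of clusters of mass $m$ obeys

$$\dot c_m=\frac\kappa2\sum_{i+j=m}c_ic_j-\kappa c_m\sum_jc_j+w(c_{m+1}-c_m)+w1_{\{m=1\}}\sum_jc_j.\tag{1.1}$$

There is a stationary solution of mass density $\rho$ exactly when $\rho\le w/\kappa$. It has $\rho-\kappa\rho^2/2w$ clusters per unit volume. At higher densities the excess mass escapes to infinite size [10].

Coagulation equations have been derived from Brownian particles by Lang and Nguyen [11] and by Hammond and Rezakhanlou [8]. In one dimension they were derived by Armendáriz [2], whose particles coagulate at a rate in their intersection local time. In all these results the interaction weakens as the number of particles grows. At a fixed interaction strength the equation can be badly wrong. On the line, without chipping, it predicts a number density of order $t^{-1}$, whereas coalescing particles have density of order $t^{-1/2}$ [4, 6]. See [5] for mass-dependent speeds.

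Majumdar, Krishnamurthy and Barma [13] introduced a lattice model of diffusion, coagulation and chipping. Their mean field calculation gave the critical density $\sqrt{1+w}-1$. Rajesh and Majumdar [16] found an exact identity for the stationary second moment, and argued from it that this value is correct in every dimension. The identity alone is compatible with condensation at any smaller density, and their argument takes the form of the transition for granted. Rafferty, Chleboun and Grosskinsky [14] observed that the model is monotone and studied it on a fixed finite lattice. The methods that prove condensation for zero range processes [3, 7] rest on product stationary measures, which are not available here. As far as we know, the phase diagram has not been proved in any dimension.

In this paper we add chipping to the particle system of [2], with constant diffusivity and a fixed coagulation rate. We show that the critical density and the number of clusters predicted by (1.1) are exact, for all values of the rates. We show that the excess mass forms a single cluster, and we identify the random scaling limit of the process that builds it. Coalescing Brownian motions were recently obtained for the condensates of the inclusion process by Kim and Landim [9]. We then prove the phase diagram of the lattice model in all dimensions.

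The second moment identity, which we adapt from [16], bounds the number of clusters from below. The new ingredient is a matching upper bound in terms of the mass held by microscopic clusters alone. It requires no assumption on their second moment. The two bounds can hold together only if the microscopic clusters carry all the mass, up to the critical density.

Our proofs need constant diffusivity and a constant coagulation rate. They do not decide the mass-dependent case considered in [15], nor the tail exponent of the critical mass distribution.

Section 2 defines the models and states the results. Section 3 treats the stationary state on the circle, Section 4 the diffusive limit, and Section 5 the lattice model.

## 2. Notation and results

### 2.1. The particle model

Fix $\Phi,w>0$. A configuration consists of $N$ particles with positions $x_i\in\mathbb R/V\mathbb Z$ and masses $m_i\in\{1,2,\dots\}$. The total mass $M=\sum m_i$ is conserved. The dynamics is as follows.

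- The particles perform independent standard Brownian motions.
- Particles $i$ and $j$ coagulate into one particle of mass $m_i+m_j$ at rate $\Phi$ with respect to $L^{ij}$. This is the local time at zero of $x_i-x_j$, normalized as in Tanaka's formula.
- Each particle with $m_i\ge2$ splits at rate $w$ into particles of masses $m_i-1$ and $1$, both placed at $x_i$.

For $w=0$ this is the system of [2] with constant coefficients and without the factor $1/N$ in the rate. The corresponding kernel is $\kappa=2\Phi$. We therefore set

$$\rho_c=\frac w{2\Phi},\qquad S(r)=r-\frac{r^2}{2\rho_c}.$$

The function $S$ is strictly concave, with its maximum at $\rho_c$.

The number of coagulations is at most $M$ plus the number of chippings. Hence the process does not explode, and the local times are integrable. With probability bounded below uniformly in the initial state, no chipping occurs in $[0,2]$ and a single particle remains at time $1$. The law of its position at time $2$ then dominates a multiple of Lebesgue measure. By Doeblin's criterion there is a unique stationary law for each $V$ and $M$, and the process converges to it in total variation.

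### 2.2. Martingales

By the *drift* of a process we mean the predictable finite variation term whose removal leaves a martingale. For a function $\phi$ with $\phi(0)=0$, the drift of $\sum\phi(m_i)$ is

$$\Phi\sum_{i<j}[\phi(m_i+m_j)-\phi(m_i)-\phi(m_j)]\,dL^{ij}-w\sum_i[\phi(m_i)-\phi(m_i-1)-\phi(1)]\,dt.\tag{2.1}$$

Let $Q$ be a function of the measure $\sum m_i\delta_{x_i}$. It is then unaffected by coagulation and chipping. Suppose that $Q$ is continuous in the positions, and smooth up to the boundary of each region where they are distinct. Suppose that $\partial_iQ$ jumps by $2Q_{ij}$ when $x_i$ crosses $x_j$ from left to right. At positive times no two diagonals are met simultaneously, so the Itô–Tanaka formula gives the drift

$$\frac12\sum_i\partial_i^2Q\,dt+\sum_{i<j}Q_{ij}\,dL^{ij}.\tag{2.2}$$

### 2.3. Two classes of mass

Declare each unit of mass to be of first or second class. Write $m_i=u_i+v_i$ for the two amounts carried by particle $i$. When the particle chips, let it emit a first class unit if $u_i\ge2$, and a uniformly chosen second class unit otherwise.

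The particles with $u_i\ge1$, carrying the masses $u_i$, then form a copy of the process. Their number is at most $N$. In particular, the stationary mean of $N$ is nondecreasing in $M$.

### 2.4. The lattice model

In the model of [13], each site $x\in\mathbb Z^d$ carries a mass $m_x\in\{0,1,\dots\}$. For each ordered pair of neighbours $(x,y)$ there are two Poisson processes of arrows.

- At rate $1/2d$, the whole mass at $x$ is added to $y$.
- At rate $w/2d$, one unit is moved from $x$ to $y$, if $m_x\ge1$.

We use the same rules on a discrete torus with $V$ sites and side at least $3$. There the chain with total mass $M$ is irreducible. Set

$$\rho_*=\sqrt{1+w}-1,\qquad S_*(r)=\frac{r(w-r)}{w(1+r)}.$$

The function $S_*$ is strictly concave, with its maximum at $\rho_*$.

We call a law on $\mathbb Z^d$ *steady* if it is translation invariant, stationary and has finite mean. We write $\varrho$ for the limit of the averages of $m_x$ over large boxes.

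### 2.5. Results

Let $m_{(1)}\ge m_{(2)}\ge\cdots$ be the ordered masses. We say that the system *has condensate $g$* if

$$E\Big|\frac{m_{(1)}}V-g\Big|\to0\qquad\text{and}\qquad\lim_{K\to\infty}\limsup_{V\to\infty}\frac1VE\sum_{i\ge2}(m_{(i)}-K)_+=0.\tag{2.3}$$

The second condition says that all the remaining mass lies in clusters of bounded size.

**Theorem 1.** *Let $V\to\infty$ and $M/V\to\rho\in(0,\infty)$. Under its stationary law, the Brownian system has condensate $(\rho-\rho_c)_+$, and*

$$\frac{EN}V\to S(\rho\wedge\rho_c).$$

The next result describes how the condensate forms. Let $\mu^V_t$ be the measure $V^{-1}\sum m_i\delta_{x_i/V}$ on the unit circle, taken at time $tV^2$. Let $\mathcal A_t$ be the image of Lebesgue measure under the Arratia flow [4] on that circle. Its law is determined by

$$E\prod_{a=1}^k\int f_a\,d\mathcal A_{t_a}=E\prod_{a=1}^kf_a(X_a(t_a)),\tag{2.4}$$

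where the $X_a$ are coalescing Brownian motions started from independent uniform points.

**Theorem 2.** *Suppose that the initial configurations are deterministic and that $\mu_0^V\to\rho\,dx$ weakly, with $\rho>0$. Then the finite-dimensional distributions of $(\mu^V_t)$ converge to those of*

$$(\rho\wedge\rho_c)\,dx+(\rho-\rho_c)_+\,\mathcal A_t.$$

Thus the hydrodynamic limit is deterministic exactly when $\rho\le\rho_c$.

The last two theorems concern the lattice model, for all $d\ge1$ and $w>0$.

**Theorem 3.** (a) *For each $r\in[0,\rho_*]$ there is a unique steady law $\nu_r$ under which $\varrho=r$ almost surely. It satisfies $\nu_r(m_0\ge1)=S_*(r)$. Every steady law is a mixture of these laws. In particular, no steady law has mean larger than $\rho_*$.*

(b) *Let the initial law be translation invariant and ergodic, with finite mean $\rho$. If $\rho\le\rho_*$, the law at time $t$ converges weakly to $\nu_\rho$. If $\rho>\rho_*$, its time averages converge weakly to $\nu_{\rho_*}$.*

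**Theorem 4.** *On the torus, let $V\to\infty$ and $M/V\to\rho$. The stationary laws converge locally to $\nu_{\rho\wedge\rho_*}$, and the system has condensate $(\rho-\rho_*)_+$.*

For both models we use the notation

$$\Gamma=\frac1{V^2}\sum_im_i^2,\qquad Z_K=\frac1V\sum_i(m_i\wedge K).$$

## 3. The stationary state on the circle

We allow any initial law of total mass $M$, with $M/V\to\rho$, since the estimates will be used again in Section 4. Fix $t>0$, put $T=tV^2$, and write

$$\langle F\rangle=\frac1T\int_0^TE[F(s)]\,ds.$$

For a measure $\mu$ on the unit circle let

$$\mathcal E(\mu)=\sum_{k\ne0}\frac{|\hat\mu(k)|^2}{2\pi^2k^2}.$$

The proof of Theorem 1 uses three lemmas, which are proved after it.

**Lemma 1.** *As $V\to\infty$,*

$$\langle\Gamma\rangle+\frac1{2t}E\big[\mathcal E(\mu_t^V)-\mathcal E(\mu_0^V)\big]=2\rho_c\Big(\frac{\langle N\rangle}V-S(\rho)\Big)+o(1).$$

Pass to a subsequence along which all the limits $c_m=\lim V^{-1}\langle\#\{i:m_i=m\}\rangle$ exist. Set

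$$n=\sum_mc_m,\qquad r=\sum_mmc_m\le\rho.$$

At most $M/K$ particles are heavier than $K$. Therefore $\langle N\rangle/V\to n$ and $\lim_K\lim_V\langle Z_K\rangle=r$.

**Lemma 2.** *For every $K$,*

$$\limsup_{V\to\infty}\langle Z_K^2\rangle\le2\rho_c(r-n).$$

*In particular $r^2\le2\rho_c(r-n)$, that is, $n\le S(r)$.*

**Lemma 3.** *Consider random masses with sum $M$, where $M/V\to\rho$. Suppose that for some $r\le\rho$,*

$$\lim_K\limsup_VE|Z_K-r|=0\qquad\text{and}\qquad E\Gamma\to(\rho-r)^2.$$

*Then (2.3) holds with $g=\rho-r$.*

**Proof of Theorem 1.** Start from the stationary law. It suffices to argue along subsequences as above. Lemma 1 becomes

$$E\Gamma=2\rho_c\big(EN/V-S(\rho)\big)+o(1).\tag{3.1}$$

Since $\Gamma\ge0$, we get $n\ge S(\rho)$. If $\rho>\rho_c$, apply this bound to the total mass $\lfloor\rho_cV\rfloor$ and use the monotonicity of Section 2.3. In either case,

$$n\ge S(\rho\wedge\rho_c).$$

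Lemma 2 gives $n\le S(r)$ with $r\le\rho$. On $[0,\rho]$ the function $S$ attains its maximum only at $\rho\wedge\rho_c$. Hence

$$r=\rho\wedge\rho_c,\qquad n=S(r).$$

Lemma 2 now reads $\limsup EZ_K^2\le r^2$. Since $\lim_K\lim_VEZ_K=r$, the first hypothesis of Lemma 3 holds. By (3.1),

$$E\Gamma\to2\rho_c\big(S(r)-S(\rho)\big)=(\rho-r)^2,$$

which is the second hypothesis. ∎

**Proof of Lemma 1.** Let $h(x)=x(1-x)$ on $[0,1]$, extended periodically. Let $p$ and $q$ each be one of the families $m,u,v$ of Section 2.3, with totals $|p|$ and $|q|$. Define

$$H(p,q)=\frac1{V^2}\sum_{i,j}p_iq_j\,h\Big(\frac{x_i-x_j}V\Big),\qquad\Lambda(p,q)=\frac1{TV}E\int_0^T\sum_{i\ne j}p_iq_j\,dL^{ij}.$$

Coagulation and chipping do not change $H(p,q)$. For $i\ne j$, the drift of $Vh((x_i-x_j)/V)$ is $dL^{ij}-(2/V)\,dt$. Consequently,

$$\Lambda(p,q)=\frac1tE\big[H(p,q)\big]_0^T+\frac2{V^2}\Big(|p||q|-\Big\langle\sum_ip_iq_i\Big\rangle\Big).\tag{3.2}$$

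Next apply (2.1) with $\phi(m)=m^2$. The boundary terms are at most $M^2=o(TV)$, so

$$\Lambda(m,m)=4\rho_c\Big(\rho-\frac{\langle N\rangle}V\Big)+o(1).\tag{3.3}$$

The Fourier series of $h$ gives $H(m,m)=M^2/(6V^2)-\mathcal E(\mu^V)$. Equating (3.2) and (3.3) for $p=q=m$ proves the lemma. ∎

**Proof of Lemma 2.** The idea is to use a test function that grows slightly less than quadratically. It ignores macroscopic clusters, and its drift can still be bounded below.

Fix $R\ge1$ and $\epsilon\in(0,1/2)$. Let $\Psi(y)=y^{2-\epsilon}$, so that $\Psi''$ is positive and decreasing. Define a periodic kernel by

$$\chi(x)=\beta e^{-x/R}\quad(0\le x<V),\qquad\beta=(1-e^{-V/R})^{-1}.$$

It jumps by $1$ at the origin and has integral $R$. Also $\beta\to1$ as $V\to\infty$, and we assume $\beta<2-\epsilon$. Put $\chi_i(x)=\chi(x-x_i)$ and

$$Y(x)=\sum_im_i\chi_i(x),\qquad Q=\int\Psi(Y(x))\,dx.$$

Let $Y_i^\pm$ be the one-sided limits of $Y$ at $x_i$, and let $U_i=\sum_{j\ne i}m_j\chi_j(x_i)$. Then

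$$Y_i^+-Y_i^-=m_i,\qquad Y_i^+=U_i+\beta m_i.$$

When the positions are distinct,

$$\partial_iQ=-\big[\Psi(Y_i^+)-\Psi(Y_i^-)\big]+\frac{m_i}R\int\Psi'(Y)\chi_i\,dx.\tag{3.4}$$

*The local time terms.* Only the first term of (3.4) jumps when $x_i$ crosses $x_j$. Let $y$ be the value of $Y$ just to the left of both particles. Then

$$\begin{aligned}-2Q_{ij}&=\Psi(y+m_i+m_j)-\Psi(y+m_i)-\Psi(y+m_j)+\Psi(y)\\&\le\Psi(m_i+m_j)-\Psi(m_i)-\Psi(m_j),\end{aligned}$$

because $\Psi''$ is decreasing. By (2.1) and (2.2), the local time terms in the drift of

$$Q+\frac1{2\Phi}\sum_i\Psi(m_i)$$

are therefore nonnegative. This process is nonnegative and at most a constant times $RM^{2-\epsilon}$, which is $o(TV)$. Taking expectations, we obtain

$$\frac1V\Big\langle\frac12\sum_i\partial_i^2Q\Big\rangle\le\frac{\rho_c}V\Big\langle\sum_i\big[\Psi(m_i)-\Psi(m_i-1)-1\big]\Big\rangle+o(1).\tag{3.5}$$

*The diffusion term.* Since $Q$ is rotation invariant, $\sum_i\partial_i^2Q=-\sum_{i\ne j}\partial_i\partial_jQ$. Differentiating (3.4) gives

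$$\frac12\sum_i\partial_i^2Q=\frac1R\sum_iU_i\big[\Psi'(Y_i^+)-\Psi'(Y_i^-)\big]-\frac1{2R^2}\sum_{i\ne j}m_im_j\int\Psi''(Y)\chi_i\chi_j\,dx.$$

In the first sum, the bracket is at least $m_i\Psi''(Y_i^+)$. In the second, split the circle into the arc running forward from $x_i$ to $x_j$ and the arc running forward from $x_j$ to $x_i$. At the point $x_i+s$ of the first arc,

$$\chi_i\chi_j=\beta\chi_j(x_i)e^{-2s/R},\qquad Y\ge Y_i^+e^{-s/R}.$$

The integral over that arc is thus at most $\beta R\chi_j(x_i)\Psi''(Y_i^+)/(2-\epsilon)$. The other arc is symmetric. It follows that

$$\frac12\sum_i\partial_i^2Q\ge\frac{(1-\epsilon)(2-\epsilon-\beta)}R\sum_i\frac{m_iU_i}{(U_i+\beta m_i)^\epsilon}.\tag{3.6}$$

Each summand is nondecreasing in $m_i$ and in $U_i$. We may therefore replace all the masses by $\tilde m_i=m_i\wedge K$. Let $\tilde Y$ be the corresponding field. Since $\tilde Y_i^+\ge1$, the sum in (3.6) is at least

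$$\sum_i\tilde m_i(\tilde Y_i^+)^{1-\epsilon}-\beta KM.$$

Between particles $\tilde Y'=-\tilde Y/R$, and the total increment of $\Psi(\tilde Y)$ around the circle is zero. Using convexity and then Jensen's inequality,

$$\sum_i\tilde m_i(\tilde Y_i^+)^{1-\epsilon}\ge\sum_i\frac{\Psi(\tilde Y_i^+)-\Psi(\tilde Y_i^-)}{2-\epsilon}=\frac1R\int\tilde Y^{2-\epsilon}dx\ge\frac VR(RZ_K)^{2-\epsilon}.$$

*The limit.* The summand on the right of (3.5) lies between $0$ and $2m_i^{1-\epsilon}$. Clusters heavier than $K'$ therefore contribute $O(K'^{-\epsilon})$, uniformly in $V$. Letting $V\to\infty$ yields

$$(1-\epsilon)^2\Big[R^{-\epsilon}\limsup_V\langle Z_K^{2-\epsilon}\rangle-\frac{K\rho}R\Big]\le\rho_c\sum_mc_m\big[\Psi(m)-\Psi(m-1)-1\big].$$

Now let $\epsilon\to0$. On the left, $Z_K\le M/V$ is bounded. On the right, dominated convergence gives the limit $2\rho_c(r-n)$. Finally let $R\to\infty$. The last assertion of the lemma follows from $\langle Z_K\rangle^2\le\langle Z_K^2\rangle$ on letting $K\to\infty$. ∎

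**Proof of Lemma 3.** Put $G_K=V^{-1}\sum(m_i-K)_+=M/V-Z_K$, so that $\lim_K\limsup_VE|G_K-g|=0$. We have

$$\frac{m_{(1)}}V\le G_K+\frac KV,\qquad\Gamma\le\frac{m_{(1)}}VG_K+\frac{KM}{V^2}.$$

The first inequality gives $E(m_{(1)}/V-g)_+\to0$. If $g>0$, the second gives $\liminf Em_{(1)}/V\ge g$. This proves the first half of (2.3). The second half follows from

$$\frac1V\sum_{i\ge2}(m_{(i)}-K)_+\le G_K-\frac{m_{(1)}}V+\frac KV.\qquad∎$$

## 4. The diffusive limit

**Proof of Theorem 2.** Fix $t>0$ and keep the notation of Section 3.

*Densities up to $\rho_c$.* Suppose $\rho\le\rho_c$. Along every subsequence considered in Lemma 2 we have $n\le S(r)\le S(\rho)$. Moreover $\mathcal E(\mu_0^V)\to0$. Lemma 1 then forces

$$\langle\Gamma\rangle\to0,\qquad E\mathcal E(\mu_t^V)\to0.\tag{4.1}$$

Hence $\mu_t^V\to\rho\,dx$ in probability.

*Densities above $\rho_c$.* Let $g=\rho-\rho_c>0$. Number the initial units of mass in their order around the circle. Put the $k$th unit in the first class if

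$$\lfloor k\rho_c/\rho\rfloor>\lfloor(k-1)\rho_c/\rho\rfloor.$$

The rescaled initial measures of the two classes converge to $\rho_c\,dx$ and $g\,dx$. The first class is a copy of the process, so (4.1) applies to it, and its measure stays asymptotically equal to $\rho_c\,dx$. It remains to show that the second class measure converges to $g\mathcal A_t$.

We first show that second class units accumulate negligible local time with one another. Let $N^u\le N$ be the number of particles that carry first class mass. Applying (3.3) to both systems gives

$$\Lambda(m,m)-\Lambda(u,u)=4\rho_c\Big(g-\frac{\langle N-N^u\rangle}V\Big)+o(1)\le4\rho_cg+o(1).$$

Now use (3.2) with $(p,q)=(u,v)$. At both times $0$ and $T$ the first class measure is asymptotically uniform, so $EH(u,v)\to\rho_cg/6$. By (4.1) and the Cauchy–Schwarz inequality, $V^{-2}\langle\sum u_iv_i\rangle\to0$. Thus $\Lambda(u,v)\to2\rho_cg$. Since $\Lambda(v,v)\ge0$, we conclude that

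$$\Lambda(v,v)=\Lambda(m,m)-\Lambda(u,u)-2\Lambda(u,v)\to0.\tag{4.2}$$

Choose $k$ second class units independently and uniformly at time zero. Let $X_1^V,\dots,X_k^V$ be their diffusively rescaled paths. Each is a standard Brownian motion in a common filtration, so the family is tight. Let $(X_a)$ be a limit point. Its components are Brownian motions in their joint filtration, and they start from independent uniform points.

Fix $a\ne b$. When $X_a^V\ne X_b^V$, the two units belong to different particles and move independently. So if $f$ is smooth and periodic, and $f''$ vanishes near $0$, then

$$f(X_a^V-X_b^V)-\int_0^{\cdot}f''(X_a^V-X_b^V)\,ds$$

is a martingale. This property passes to the limit. It shows that $X_a$ and $X_b$ are orthogonal until they meet.

Let $\ell^V$ be the local time at zero of $X_a^V-X_b^V$. It grows only while the two units belong to different particles. Averaging over the choice of the units and using (4.2),

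$$E\ell_t^V=\frac{TV\,\Lambda(v,v)}{V\,|v|^2}\to0.$$

The process $h(X_a^V-X_b^V)-\ell^V$ is a supermartingale. In the limit, $h(X_a-X_b)$ is therefore a nonnegative supermartingale, and it stays at zero once it gets there. Hence $X_a$ and $X_b$ stay together after they meet.

By Lévy's characterization, applied between successive meetings, the $X_a$ are coalescing Brownian motions. The joint moments of the second class measure thus converge to those of $g\mathcal A$ given by (2.4). All the measures have bounded mass, so convergence of moments proves the theorem. ∎

## 5. The lattice model

We use the standard consequences of the construction by arrows. The state of a finite set at a given time depends on the initial state only through a random finite set, whose size has exponential tails. Weak limits of time averages, and local limits of stationary laws on tori, are therefore stationary.

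Two configurations driven by the same arrows keep their order. No arrow increases the $\ell^1$ distance between them.

For a translation invariant law of finite mean, the expected flow across the boundary of a box is at most of the order of that boundary. Hence $\varrho$ is conserved. In particular, conditioning a steady law on $\varrho$ gives steady laws.

Let $\mathcal L$ be the generator, and set

$$\Delta f(x)=\frac1{2d}\sum_{y\sim x}\big(f(y)-f(x)\big),\qquad 1_x=1_{\{m_x\ge1\}},\qquad j_x=m_x+w1_x.$$

Then $\mathcal Lm_x=\Delta j_x$. For a translation invariant law with mean $\rho$, put $s=E1_0$ and

$$B(z)=\tfrac12E[j_0m_z+j_zm_0]\quad(z\ne0),\qquad B(0)=w(\rho-s).$$

If the second moment is finite, the product rule gives

$$E\mathcal L(m_0m_z)=E[m_z\Delta j_0+m_0\Delta j_z]-2E[m_0^2+w1_0]\,\Delta\delta_0(z)=2\Delta B(z).\tag{5.1}$$

The second equality uses $E[j_0m_0]-E[m_0^2+w1_0]=B(0)$. This is the computation of [16]. We also record that

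$$\rho(\rho+ws)-w(\rho-s)=w(1+\rho)\big(s-S_*(\rho)\big).\tag{5.2}$$

We again postpone the proofs of three lemmas. The first is the counterpart of Lemma 2. The second follows the coupling method of Liggett [12] and Andjel [1].

**Lemma 4.** *If a steady law has $\varrho=r$ almost surely, then $s\le S_*(r)$.*

**Lemma 5.** *Let $(\eta,\xi)$ have a translation invariant law of finite mean which is stationary when both configurations use the same arrows. Then almost surely $\eta\le\xi$ or $\xi\le\eta$.*

**Lemma 6.** *Start from a bounded, translation invariant, ergodic configuration of mean $r$. Then*

$$\liminf_{T\to\infty}\frac1T\int_0^Ts_t\,dt\ge S_*(r).$$

**Proof of Theorems 3 and 4.** We begin with a consequence of Lemma 4 and of the strict concavity of $S_*$. Conditioning on $\varrho$ shows that a steady law satisfies $s\le ES_*(\varrho)$. If its mean is at most $\rho$, Jensen's inequality gives

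$$s\le S_*(\rho\wedge\rho_*),\quad\text{with equality only if }\varrho=\rho\wedge\rho_*\text{ almost surely.}\tag{5.3}$$

*Existence.* Consider the stationary law on the torus, with occupation probability $s_V$. By (5.1), $B$ is harmonic, and hence equal to $B(0)$ everywhere. Sum this equality over $z\ne0$, and use $\sum_{z\ne0}m_z=M-m_0$ together with (5.2). The result is

$$E\Gamma=w\Big(1+\frac MV\Big)\Big(s_V-S_*\Big(\frac MV\Big)\Big)-\frac{ws_V}V.\tag{5.4}$$

Thus $s_V\ge S_*(M/V)$. Since $s_V$ is nondecreasing in $M$, we get $\liminf s_V\ge S_*(\rho\wedge\rho_*)$.

Any local limit point is steady, with mean at most $\rho$. By (5.3) it has $\varrho=\rho\wedge\rho_*$ and $s=S_*(\rho\wedge\rho_*)$. This constructs $\nu_r$ for every $r\le\rho_*$.

*Classification.* Take two steady laws with deterministic densities $r\le r'$. Run them with the same arrows from independent initial states, and take a limit point of the time averages. By Lemma 5 the two configurations are ordered. If $r=r'$, ordered configurations with equal densities coincide almost surely, which proves uniqueness. If $r<r'$, the denser configuration is the larger one.

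A steady law with $\varrho=r'>\rho_*$ would therefore dominate $\nu_{\rho_*}$. It would have $s\ge S_*(\rho_*)>S_*(r')$, contrary to Lemma 4. Conditioning on $\varrho$ completes the proof of Theorem 3(a).

*The torus.* Put $r=\rho\wedge\rho_*$. By uniqueness, the stationary laws converge locally to $\nu_r$. For a fixed box $A$, translation invariance gives

$$E|Z_K-r|\le E\Big|\frac1{|A|}\sum_{x\in A}(m_x\wedge K)-r\Big|.$$

Let $V\to\infty$, then $K\to\infty$, and then $A\uparrow\mathbb Z^d$. The right side tends to zero, because $\varrho=r$ under $\nu_r$. By (5.4),

$$E\Gamma\to w(1+\rho)\big(S_*(r)-S_*(\rho)\big)=(\rho-r)^2.$$

Here we used $wS_*(\rho_*)=\rho_*^2$ and $w=\rho_*^2+2\rho_*$. Lemma 3 now proves Theorem 4.

*Convergence.* Consider an ergodic initial law of mean $\rho>0$. For each $r<\rho$, truncation followed by independent thinning produces a bounded ergodic configuration of mean $r$ below it. By Lemma 6 and monotonicity, every limit point of the time averages has $s\ge S_*(\rho\wedge\rho_*)$. Such a limit point is steady, with mean at most $\rho$. By (5.3) it equals $\nu_{\rho\wedge\rho_*}$.

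Now suppose $\rho\le\rho_*$. Run the process $\eta$ together with a stationary copy $\xi$ of law $\nu_\rho$, using the same arrows. Every limit point of the time averages of the pair has both marginals equal to $\nu_\rho$. By Lemma 5 it is supported on $\{\eta=\xi\}$. The variable $(\xi_0-\eta_0)_+$ is at most $\xi_0$, so it is uniformly integrable, and its expectation tends to zero in time average. Since the two means agree,

$$E|\eta_0-\xi_0|=2E(\xi_0-\eta_0)_+.$$

The left side is nonincreasing in time, so it tends to zero. This proves Theorem 3(b). ∎

**Proof of Lemma 4.** Put $\psi_x=m_x\wedge K$, and let $B^K$ be the function $B$ associated with the law of $\psi$. We compare two operations: applying an arrow to $m$ and then truncating, and applying the same arrow to $\psi$. For an arrow from $x$ to $y$, the first operation has

- a deficit $(\psi_x+\psi_y-K)_+$ at $y$, if the whole mass moves;
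- a deficit $1_x1_{\{m_y\ge K\}}$ at $y$ and an excess $1_{\{m_x>K\}}$ at $x$, if one unit moves.

The excess occurs at mean rate $wP(m_0>K)$ per site. Since $E\psi_0$ is stationary, the deficit occurs at the same mean rate. All the values involved are at most $2K$. Applying stationarity to $\psi_0\psi_z$ and using (5.1) therefore gives

$$|\Delta B^K(z)|\le CK\,P(m_0>K),$$

where $C$ depends only on $w$. The right side tends to zero because the mean is finite.

As $K\to\infty$, $B^K$ increases to $B$, and $B(0)$ is finite. By induction on $|z|$, the function $B$ is finite and harmonic everywhere. A nonnegative harmonic function on $\mathbb Z^d$ is constant, so

$$B^K(z)\le B(z)=w(r-s)\qquad\text{for all }z.$$

Average $B^K(x-y)$ over distinct $x,y$ in a large box. The ergodic theorem for bounded variables gives

$$E\big[(\bar\psi+w\bar1)\,\bar\psi\big]\le w(r-s),$$

where a bar denotes the spatial average. As $K\to\infty$, $\bar\psi$ increases to $r$. Hence $r(r+ws)\le w(r-s)$, and (5.2) concludes the proof. ∎

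**Proof of Lemma 5.** By stationarity, $E|\eta_0-\xi_0|$ is constant in time. So almost surely no arrow can strictly decrease the $\ell^1$ distance. If $\eta-\xi$ had opposite signs at two neighbours, moving the whole mass from one to the other would decrease it. This situation therefore has probability zero.

Suppose that opposite signs occur with positive probability at sites $x$ and $y$, and choose their graph distance to be minimal. Let $x'$ be a neighbour of $x$ that is closer to $y$. On that event $\eta_{x'}=\xi_{x'}$ almost surely, by minimality. Moving the whole mass from $x$ to $x'$ then creates opposite signs at a smaller distance. This happens at a positive rate, which contradicts stationarity and minimality. ∎

**Proof of Lemma 6.** For $\lambda>0$, let $k$ be the even probability kernel on $\mathbb Z^d$ that satisfies $\Delta k=\lambda(k-\delta_0)$. Its Fourier transform takes values in $(0,1]$. Hence

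$$D(t):=\sum_zk(z)\operatorname{Cov}\big(m_0(t),m_z(t)\big)\ge\operatorname{Var}\big((k*m)_0\big)\ge0.$$

Second moments are finite at all times, because the initial configuration is bounded. By ergodicity, the initial spectral measure has no atom at zero. Therefore $D(0)\to0$ as $\lambda\to0$.

By (5.1), $D'=2\lambda\big[\sum_zk(z)B(z)-B(0)\big]$. Moreover,

$$\sum_zk(z)B(z)\le r^2+D+wE\big[1_0(k*m)_0\big]\le r^2+D+ws_tr+w\sqrt D.$$

With (5.2) this gives

$$D'\le2\lambda\Big[w(1+r)\big(s_t-S_*(r)\big)+D+w\sqrt D\Big].$$

Take $\lambda=\epsilon/T$ with $\epsilon\in(0,1)$. Gronwall's lemma gives $D\le C\epsilon+o(1)$ on $[0,T]$ as $T\to\infty$, with $C$ depending only on $r$ and $w$. Integrating the differential inequality and using $D(T)\ge0$, we find

$$0\le2\epsilon\Big[w(1+r)\Big(\frac1T\int_0^Ts_t\,dt-S_*(r)\Big)+C\sqrt\epsilon\Big]+o(1).$$

Let $T\to\infty$ and then $\epsilon\to0$. ∎
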